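\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\del}{\partial}
\newcommand{\PLbar}{\overline{\mathrm{PL}}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\PL}{PL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Sing}{Sing}

\title{$\PL(M)$ has a Polish completion of the right homotopy type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We give the group of piecewise linear homeomorphisms of any compact polyhedron a natural separable, metrizable group topology with the weak homotopy type of the simplicial group of PL homeomorphisms. Its completion has the same weak homotopy type. It is the Polish group of those homeomorphisms that can be approximated by PL homeomorphisms at a superpolynomial rate. The main tool is a PL version of the Edwards--Kirby deformation theorem with polynomial bounds. We also realize the passage from vector bundles to PL bundles to topological bundles by inclusions of Polish groups acting on $\R^n$.
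\end{abstract}

\section{Introduction}

The homeomorphisms of a compact manifold form a Polish (separable, completely metrizable) group, as do its diffeomorphisms. In both cases the homotopy type of the group governs the classification of bundles. The piecewise linear category has had to manage without such a group. In place of a topology on $\PL(M)$ one uses the simplicial group $\PL_\bullet(M)$, whose $q$-simplices are the PL homeomorphisms of $\Delta^q\times M$ commuting with projection to $\Delta^q$.

The search for a good topology on $\PL(M)$ itself is old. As Mann recalls in \cite{Mann}, Milnor, Stasheff and Wall made proposals in the problem list of the 1963 Seattle conference \cite[problems 39--40]{Lashof}, and no choice was settled on. The known results are discouraging. For a closed manifold of dimension at least five, the uniform topology gives $\PL(M)$ the weak homotopy type of a union of components of $\Homeo(M)$ \cite{GH}, so it loses the difference between PL and TOP found by Kirby and Siebenmann \cite{KS}. Moreover, there is no Polish group topology on $\PL(M)$. This was proved by Cohen and Kallman \cite{CK} in dimension one, and by Mann \cite{Mann} in general.

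We show that there is nevertheless a natural topology with the right homotopy type, and that completing it does not change this homotopy type. Let $X$ be a compact polyhedron. A PL homeomorphism of $X$ has \emph{complexity at most $k$} if it has at most $k$ affine pieces and is $k$-bi-Lipschitz (Definition \ref{complexity def}). For $f\in\Homeo(X)$, let $\alpha_k(f)$ be the uniform distance from $f$ to the set of these maps, and put
$$\PLbar(X)=\{f\in\Homeo(X): k^r\alpha_k(f)\to 0 \text{ for every } r\}.$$
This imitates the description of smooth functions by their rate of polynomial approximation, with the pieces free to move as in nonlinear approximation theory \cite{DeVore}.

\begin{theorem}\label{main thm}
For every compact polyhedron $X$, the set $\PLbar(X)$ is a group. It has a Polish group topology, finer than the uniform topology, in which $\PL(X)$ is dense. With the induced topology on $\PL(X)$, both natural maps
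$$|\PL_\bullet(X)|\longrightarrow \PL(X)\longrightarrow \PLbar(X)$$
are weak homotopy equivalences.
\end{theorem}

The theorem also holds for homeomorphisms fixing a subpolyhedron pointwise. The two maps remain weak equivalences if $\PL(X)$ is given instead the direct limit topology of its subsets of bounded complexity. There are no restrictions on dimension. On passing to classifying spaces, we see that PL bundles with fiber $X$ over a compact polyhedron are the same, up to isomorphism, as ordinary fiber bundles with structure group $\PLbar(X)$.

Passing to the completion cannot be avoided, even if separability is given up. Once it is taken, the topology is determined by the abstract group.

\begin{proposition}\label{sharp prop}
Let $M$ be a compact PL manifold of positive dimension.

(a) No Hausdorff group topology on $\PL(M)$ in which all PL isotopies are continuous paths is a Baire space. In particular, none is completely metrizable.

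(b) $\PLbar(M)$ has only one Polish group topology.
\end{proposition}

A familiar defect of the simplicial theory is that a smooth path of matrices is usually not a PL isotopy of $\R^n$. The comparison of vector bundles with PL bundles therefore has to pass through piecewise differentiable maps, which do not form a group. In our topology it is given by an inclusion of groups.

\begin{theorem}\label{euclid thm}
There is a Polish group $\PLbar(\R^n)$, containing all PL homeomorphisms of $\R^n$, with continuous inclusions
$$\GL_n(\R)\subset \PLbar(\R^n)\subset\Homeo(\R^n),$$
such that $|\PL_\bullet(\R^n)|\to\PLbar(\R^n)$ is a weak homotopy equivalence. Under this equivalence, extending the structure group of a vector bundle over a compact polyhedron gives its usual PL triangulation.
\end{theorem}

Both theorems rest on the following statement, which we prove in a local form that allows parameters (Theorem \ref{deform thm}).

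\begin{theorem}\label{isotopy thm}
For each compact polyhedron $X$ there is a constant $C$ with the following property. If $f\in\PL(X)$ has complexity at most $k\geq2$ and moves points by at most $\eta\leq k^{-C}$, then $f$ is joined to the identity by a PL isotopy of complexity at most $k^C$ that moves points by at most $C\eta$.
\end{theorem}

The models for this are the local contractibility theorems of \v{C}ernavski\u{\i} \cite{Cernavskii} and Edwards--Kirby \cite{EK}, and Siebenmann's version for polyhedra \cite{Siebenmann}. Their literal analog for PL isotopies is false, and the threshold $k^{-C}$ is optimal apart from the exponent (Remark \ref{torus rk}). Our proof does not use the torus trick. Suppose that $f$ is supported very near finitely many $d$-planes. Away from finitely many $(d-1)$-planes, $f-\id$ is then almost invariant under translation along the $d$-planes. We make it exactly invariant, remove it by the Alexander trick in the transverse directions, and continue with $d-1$.

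Other models of the homotopy type of $\PL_\bullet(X)$ are known. Its geometric realization is a group, though not one acting effectively on $X$, and for manifolds Mn\"ev \cite{Mnev} gives combinatorial models of its classifying space. We claim no priority for the idea of a direct limit topology, and we do not compare our topologies with the individual proposals in \cite{Lashof}.

\section{Topologies defined by complexity}

\subsection{General results}

We use the maximum norm on $\R^N$, and write $d(f,g)=\sup_x|f(x)-g(x)|$.

\begin{definition}\label{complexity def}
A \emph{piece} in $\R^N$ is the convex hull of at most $N+1$ points. A map on a compact polyhedron \emph{has at most $k$ pieces} if its domain is a union of at most $k$ pieces, possibly overlapping, on each of which it is affine. An embedding has \emph{complexity at most $k$} if it has at most $k$ pieces and is $k$-bi-Lipschitz.

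A \emph{PL family} over a compact polyhedron $P$ is a map $F:P\to\PL(X)$ for which $(p,x)\mapsto(p,F(p)x)$ is PL. The complexity of $F$ is that of this homeomorphism of $P\times X$.
\end{definition}

Two elementary facts will be used throughout.

\begin{enumerate}
\item[(F1)] In a fixed dimension, $k\geq 2$ hyperplanes determine at most $k^C$ cells, and the bounded cells can be triangulated with at most $k^C$ simplices. Consequently, sums and compositions of boundedly many maps with at most $k$ pieces have at most $k^C$ pieces. On a box, so do the minimum of $k$ affine functions and the Euclidean nearest point projection onto a polytope defined by $k$ inequalities. (The projection is affine on the preimage of each open face.)
\item[(F2)] In a fixed compact polyhedron, points $x,y$ of one component are joined by a polygonal path of length at most $C|x-y|$. So a self-map that is $k$-Lipschitz on each member of a finite cover by subpolyhedra, with $k\geq1$, is $Ck$-Lipschitz.
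\end{enumerate}

Fix a compact polyhedral pair $(X,A)$, and let $G=\PL(X,A)$ be the group of PL homeomorphisms of $X$ fixing $A$ pointwise. Set $G_1=\{\id\}$. For $k\geq2$, let $G_k$ consist of the identity and the elements of complexity at most $k$. Each $G_k$ is compact in the uniform topology: apply the Arzel\`a--Ascoli theorem and take limits of the vertices of the pieces. Also $G_k^{-1}=G_k$, and by (F1) there is an integer $b$ with $G_kG_k\subset G_{k^b}$ for all $k$. For $f\in\Homeo(X)$ and $r\geq 0$, define
$$\alpha_k(f)=d(f,G_k),\qquad \|f\|_r=\sup_{k\geq1}k^r\alpha_k(f).$$
Let $\overline G=\PLbar(X,A)$ be the set of $f$ for which every $\|f\|_r$ is finite. A subset is \emph{bounded} if each $\|\cdot\|_r$ is bounded on it. These notions do not depend on the PL embedding of $X$ in Euclidean space.

\begin{proposition}\label{polish prop}
$\overline G$ is a group. It has a Polish group topology in which a sequence converges to $f$ if and only if it is bounded and converges uniformly to $f$. The subgroup $G$ is dense.
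\end{proposition}

\begin{proof}
If $f',g'\in G_k$, then $d(f^{-1},f'^{-1})\leq k\,d(f,f')$ and $d(fg,f'g')\leq d(f,f')+k\,d(g,g')$. Thus $\alpha_k(f^{-1})\leq k\alpha_k(f)$ and $\alpha_{k^b}(fg)\leq\alpha_k(f)+k\alpha_k(g)$. Since $\alpha_k$ decreases with $k$, we get
\begin{gather*}
\|f^{-1}\|_r\leq\|f\|_{r+1},\qquad \|fg\|_r\leq 2^{br}\bigl(\|f\|_{br}+\|g\|_{br+1}\bigr),\\
\|f\|_r^2\leq d(f,\id)\,\|f\|_{2r}.
\end{gather*}
The first line shows that $\overline G$ is a group, and that products of bounded sets are bounded. The second shows that $\|f_i\|_r\to0$ for all $r$ exactly when $(f_i)$ is bounded and converges uniformly to $\id$. This condition is preserved by conjugation by a fixed element. Hence the sets $\{f:\|f\|_r<1/r\}$, $r=1,2,\ldots$, form a base of identity neighborhoods for a group topology with the stated convergent sequences. It is Hausdorff and first countable, so metrizable.

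A sequence $(f_i)$ that is Cauchy for the two-sided uniformity converges in $\Homeo(X)$. It is bounded, as one sees by writing $f_i=(f_if_j^{-1})f_j$ with $j$ large and fixed. Each $\alpha_k$ is continuous for $d$, so the limit lies in $\overline G$. Thus $\overline G$ is completely metrizable.

Given $f\in\overline G$, let $g_k$ be a nearest point of $G_k$. Then $\alpha_j(g_k)\leq2\alpha_j(f)$ for $j<k$, and $\alpha_j(g_k)=0$ for $j\geq k$. So $g_k\to f$, and $G$ is dense. Each $G_k$ is bounded, hence compact in the new topology, so $\overline G$ is separable.
\end{proof}

From now on $G$ has the topology induced from $\overline G$. We write $G_{\lim}$ for the same group with the direct limit topology of the $G_k$. Countable direct limits of compact Hausdorff spaces commute with finite products, so this is also a topological group. Each of its compact subsets lies in some $G_k$. A PL family over a compact polyhedron takes its values in one $G_k$, so we have continuous maps
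$$|\PL_\bullet(X,A)|\longrightarrow G_{\lim}\longrightarrow G\longrightarrow\overline G.$$

\subsection{Completeness and uniqueness}

We use a lemma of Kallman \cite{Kallman}, stated in \cite[Lemma 2.1]{Mann}. Suppose that a subgroup of $\Homeo(M)$ has nontrivial elements supported in every nonempty open set. Then the sets $\{f:f(\overline U)\subset\overline V\}$, for $U,V$ open in $M$, are closed in every Hausdorff group topology $\tau$ on the subgroup. The Baire category argument below follows the approach of \cite{CK}.

\begin{proof}[Proof of Proposition \ref{sharp prop}]
Finite intersections of Kallman's sets give a neighborhood base at each point for the uniform topology. It follows that uniformly compact sets are $\tau$-closed, and that uniformly open sets are $\tau$-Borel.

(a) Suppose that $\tau$ is a Baire group topology on $\PL(M)$. One of the closed sets $G_k$ has interior, so some $G_l$ is a neighborhood of the identity. Choose $g$ supported inside a top dimensional simplex, whose derivative takes more than $l$ values. The Alexander isotopy $g_t$, which shrinks $g$ to the identity as $t\to0$, is PL and lies outside $G_l$ for all $t>0$. It is therefore not $\tau$-continuous.

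(b) Let $\tau$ be a Polish group topology on $\PLbar(M)$. The functions $\|\cdot\|_r$ are $\tau$-Borel, so the identity map from $\tau$ to the topology of Proposition \ref{polish prop} is Borel. A bijective Borel homomorphism of Polish groups is a homeomorphism \cite{Kechris}.
\end{proof}

\section{Small isotopies in $\PL(X)$}

Every compact polyhedron is PL homeomorphic to a union of faces of a cube. Indeed, given a triangulation with vertex set $V$, send the barycenter of each simplex to its indicator vector in $[0,1]^V$ and extend linearly over the barycentric subdivision. The image consists of the points with largest coordinate $1$ whose nonzero coordinates span a simplex. Subcomplexes also go to unions of faces.

So let $Y$ be a union of faces of $[0,1]^N$. For $\Omega\subset Y$, let $\Omega(\epsilon)$ be its closed $\epsilon$-neighborhood in $Y$. We call $f\in\PL(Y)$ \emph{$(k,\eta)$-small on $\Omega$} if
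\begin{itemize}
\item $\Omega$ is covered by at most $k$ pieces in $Y$, on each of which $f$ is affine,
\item $f$ is $k$-bi-Lipschitz on $\Omega$, and
\item $f$ and $f^{-1}$ move points of $\Omega$ by at most $\eta$.
\end{itemize}
A PL isotopy $h_t$, $0\leq t\leq1$, is \emph{adapted to $f$} if $h_0=\id$, each $h_t$ fixes pointwise every face that $f$ fixes pointwise, and each $h_t$ preserves every coordinate function that $f$ preserves.

\begin{theorem}\label{deform thm}
There is a constant $C=C(N)$ with the following property. Let $k\geq2$ and $\eta\leq k^{-C}$, and let $f\in\PL(Y)$ be $(k,\eta)$-small on $\Omega(1/k)$. Then there is an isotopy $h_t$ adapted to $f$, of complexity at most $k^C$, with $h_1=f$ on $\Omega$ and $d(h_t,\id)\leq C\eta$ for all $t$.
\end{theorem}

Theorem \ref{isotopy thm} is the case $\Omega=Y$.

\subsection{Reducing the support}

For $I\subset\{1,\ldots,N\}$, write points of $\R^N$ as $(x,z)\in\R^I\times\R^{I^c}$. By a \emph{plane} we mean an affine subspace of any dimension. If a plane is the graph of an affine map $\R^I\to\R^{I^c}$, its \emph{slope over $I$} is the largest absolute value of a matrix entry of that map (zero if there are no entries). Otherwise its slope is infinite. A plane has \emph{type $I$} if its slope over $I$ is at most $1$. Every plane has at least one type, by Cramer's rule applied to a largest minor. List the subsets of $\{1,\ldots,N\}$ as $I_1,\ldots,I_{2^N}$, in order of nonincreasing size.

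In the next lemma and its proof, $K$ stands for a power of $k$ whose exponent depends only on $N$. It may increase from one occurrence to the next.

\begin{lemma}\label{step lem}
Let $k\geq 2$, and let $f$ be $(k,\eta)$-small on $\Omega(1/k)$. Suppose that the points of $\Omega(1/k)$ moved by $f$ lie within $\eta$ of a union of at most $k$ planes, each having a type $I_i$ with $i\geq j$. If $0<\eta\leq1/K$, then there is an isotopy $h_t$ adapted to $f$, of complexity at most $K$, such that
\begin{enumerate}
\item[(i)] $d(h_t,\id)\leq\sup_{y\in\Omega(1/k)}|f(y)-y|$, and
\item[(ii)] the points of $\Omega$ where $h_1\neq f$ lie within $K\eta^{1/3}$ of a union of at most $K$ planes, each having a type $I_i$ with $i>j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $I=I_j$, $m=1+2N$, $e=m\eta$ and $\rho=\eta^{1/3}$. The hypothesis on $\eta$ lets us assume that $K\rho$ is as small as we like, for each of the finitely many $K$ that arise below.

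\medskip\noindent\emph{Step 1: flat and steep planes.}
Choose $\theta\geq1$ with $\theta+\frac1{k+1}\leq2$ so that none of the given planes has slope over $I$ in $(\theta,\theta+\frac1{k+1}]$. Call a given plane \emph{flat} if its slope is at most $\theta$, and \emph{steep} otherwise. Every steep plane has a type later than $I$.

If the graph of $\sigma$ is flat and $\Pi$ is steep, there is a hyperplane $L\subset\R^I$ such that
\begin{equation}\label{steep eq}
\dist\bigl((x,\sigma(x)),\Pi\bigr)\geq\dist(x,L)/K\qquad\text{for all }x.
\end{equation}
If $\Pi$ has infinite slope, it projects into a hyperplane because $\dim\Pi\leq|I|$, and we take that hyperplane. Otherwise $\Pi$ is the graph of a map $\sigma'$ of slope $\theta'$, attained in some component $\sigma'_l$. Take $L=\{\sigma'_l=\sigma_l\}$. Then $|\sigma'_l(x)-\sigma_l(x)|\geq(\theta'-\theta)\dist(x,L)$. The function $\sigma'_l(x)-z_l$ vanishes on $\Pi$ and is $(1+N\theta')$-Lipschitz. Since $(\theta'-\theta)/(1+N\theta')\geq1/K$, this gives \eqref{steep eq}.

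\medskip\noindent\emph{Step 2: chambers.}
Let $\mathcal A$ be the set of affine functions on $\R^I$ consisting of the constants $0$ and $1$ and all components of the maps whose graphs are the flat planes. The following hyperplanes of $\R^I$ are called \emph{walls}:
\begin{enumerate}
\item[(W1)] the hyperplanes $L$ from Step 1;
\item[(W2)] for each of the given pieces of $f$, boundedly many hyperplanes covering the frontier of its projection to $\R^I$;
\item[(W3)] the sets $\{a-a'=ie\}$, where $a,a'\in\mathcal A$ have nonconstant difference and $i$ is an integer with $|i|\leq10|\mathcal A|$;
\item[(W4)] the sets $\{x_l=i/(4mk)\}$, for $l\in I$ and integers $0\leq i\leq4mk$.
\end{enumerate}
There are at most $K$ walls. Their complement in $[0,1]^I$ has at most $K$ components, the \emph{chambers}, which are open and convex. Let $\delta(x)$ be the smaller of $1$ and the distance from $x$ to the walls. On a chamber $c$ this is a minimum of at most $K$ affine functions, so
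$$c_\lambda=\{x\in c:\delta(x)\geq\lambda\rho\}$$
is a compact convex polytope for $\lambda>0$. (If $I=\emptyset$, there are no walls, there is one chamber, and $\delta=1$.) Discard the chambers with $c_3=\emptyset$. In each remaining chamber, choose $x_c\in c_3$.

\medskip\noindent\emph{Step 3: tubes.}
Fix $c$. Order $\mathcal A$ by value at $x_c$, and split it into \emph{clusters} at the gaps longer than $10e$. By (W3), the difference of two functions in one cluster varies by less than $e$ on $c$, and functions in different clusters differ by more than $10e$ throughout $c$.

In each cluster $\beta$ choose a representative $a_\beta$, taking the constant $0$ or $1$ if either is present. They cannot both be present. Let $J_\beta$ be the closed $4e$-neighborhood of the convex hull of $\{a(x_c)-a_\beta(x_c):a\in\beta\}$. This interval has length at most $K\eta$ and has $0$ in its interior. For each $x\in c$, the interval $a_\beta(x)+J_\beta$ contains the $3e$-neighborhood of $\{a(x):a\in\beta\}$, and lies within $5e$ of the convex hull of this set. In particular, these intervals are disjoint for different $\beta$.

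Given a flat plane, replace each of its components by the representative of its cluster. This gives an affine map $s:\R^I\to\R^{I^c}$ with matrix entries at most $2$ in absolute value. Let $B\subset\R^{I^c}$ be the product of the corresponding intervals $J_\beta$. We use the coordinates $(x,\zeta)$, where $\zeta=z-s(x)$; this affine change of coordinates is $m$-bi-Lipschitz. The associated \emph{tube} is
$$T=Y\cap\{x\in c,\ \zeta\in B\}.$$
We count planes giving the same clusters only once. Distinct tubes are then disjoint. Each point of $T$ is within $K\eta$ of the point of its flat plane with the same $x$. Conversely, a point of $Y$ over $c$ within $\eta$ of a flat plane is within $e$ of it in the $z$ direction, so lies in its tube.

Keep only the tubes that meet $\Omega$. By (W4) they have diameter at most $1/(2k)$, so each has a neighborhood in $Y$ contained in $\Omega(1/k)$. Tubes have two further properties.

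First, $T=c\times(B\cap Z)$ for a closed cone $Z\subset\R^{I^c}$ that is a union of faces of orthants. Indeed, membership in $Y$ depends only on the position of each coordinate relative to $0$ and $1$. The coordinates of $x\in c$ lie in $(0,1)$. If $s_l$ is the constant $0$ or $1$, the position of $z_l$ is determined by the sign of $\zeta_l$. Otherwise, disjointness of the intervals shows that $z_l$ never equals $0$ or $1$ on $c\times B$, so its position is constant.

Second,
\begin{equation}\label{margin eq}
\text{if $(x,\zeta)\in T\cap\supp f$ and $x\in c_1$, then $B$ contains the $2e$-ball about $\zeta$.}
\end{equation}
Such a point is within $\eta$ of one of the given planes. By \eqref{steep eq}, its distance to each steep plane is at least $\rho/K-K\eta>\eta$. So the plane is flat, and each $z_l$ is within $e$ of $a(x)$ for some $a\in\mathcal A$. By disjointness of the intervals, $a$ belongs to the cluster used for the coordinate $l$. This proves \eqref{margin eq}.

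\medskip\noindent\emph{Step 4: $f$ is almost a product on a tube.}
In the coordinates of $T$, write
$$f(x,\zeta)=(x,\zeta)+w_x(\zeta),\qquad x\in c_1,\ \zeta\in B\cap Z.$$
Then $|w|\leq e$. Extend $w_x$ by zero to $Z$, and let $F(x,\zeta)=(x,\zeta)+w_x(\zeta)$ on $c_1\times Z$. By \eqref{margin eq}, $F$ maps into $c\times Z$. It is $K$-bi-Lipschitz, since a moved point travels at most $e$ and is at distance at least $2e$ from the points with $\zeta\notin B$. Its image contains $c_{3/2}\times Z$: if a point $p$ of this set is not fixed, then $f^{-1}(p)$ is within $e$ of $p$, so lies in $T$ over $c_1$ by \eqref{margin eq}.

We claim that
\begin{equation}\label{tangent eq}
|w_x(\zeta)-w_{x'}(\zeta)|\leq K\rho^2|x-x'|\qquad(x,x'\in c_1,\ \zeta\in Z).
\end{equation}
We may assume $\zeta\in B$ and $x\neq x'$. The segment from $(x,\zeta)$ to $(x',\zeta)$ lies in $T$, and is a finite union of segments each contained in a piece $\tau$. Let $(v,0)$ be its unit direction. It suffices to bound the derivative $Dw(v,0)$ on each such $\tau$ where $f$ is not the identity. In that case $\tau\subset\supp f$. By \eqref{margin eq}, the convex set $\tau\cap\{x\in c_1\}$ meets $T$ in a relatively open and closed subset, so it lies in $T$. By (W2), the projection of $\tau$ contains $c$. Thus $T$ contains a relatively open part of $\tau$, and the linear map $Dw$ has norm at most $K$ on the directions parallel to $\tau$.

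Choose points of $\tau$ over $x_c$ and $x_c+\rho v$. Both lie in $T$, so their difference is $\rho(v,0)+(0,\xi)$ with $|\xi|\leq K\eta$. Both summands are parallel to $\tau$. Hence
$$\rho\,|Dw(v,0)|\leq2e+K|\xi|\leq K\eta=K\rho^3,$$
which proves \eqref{tangent eq}.

Write $w=(w^1,w^2)\in\R^I\times\R^{I^c}$, and define $\phi_x:Z\to Z$ by $\phi_x(\zeta)=\zeta+w^2_x(\zeta)$. We show that \emph{$\phi_x$ is a $K$-bi-Lipschitz homeomorphism of $Z$ for each $x\in c_2$.} The upper Lipschitz bound is clear. Given $\zeta,\zeta'$, put $x'=x+w^1_x(\zeta)-w^1_x(\zeta')\in c_1$. Then
$$F(x,\zeta)-F(x',\zeta')=\bigl(0,\phi_x(\zeta)-\phi_x(\zeta')\bigr)+w_x(\zeta')-w_{x'}(\zeta').$$
By \eqref{tangent eq},
$$|\phi_x(\zeta)-\phi_x(\zeta')|\geq(K^{-1}-K\rho^2)\max(|x-x'|,|\zeta-\zeta'|),$$
which gives the lower bound.

For surjectivity, let $\zeta'\in Z$, and let $\phi_x(\zeta)$ be a nearest point of the closed set $\phi_x(Z)$, at distance $D\leq e$. The point $(x+w^1_x(\zeta),\zeta')$ lies over $c_{3/2}$, so equals $F(x'',\zeta'')$ for some $(x'',\zeta'')$. It is at distance $D$ from $F(x,\zeta)$, so $|x-x''|\leq KD$. Since $\zeta'=\phi_{x''}(\zeta'')$,
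$$D\leq|\phi_x(\zeta'')-\phi_{x''}(\zeta'')|\leq K\rho^2D.$$
Thus $D=0$.

\medskip\noindent\emph{Step 5: the isotopy.}
For $x\in c_1$ and $0\leq t\leq1$, truncate each coordinate of $x-x_c$ to $[-t,t]$, add $x_c$, and let $\gamma(x,t)$ be the Euclidean nearest point of $c_2$. The map $\gamma$ has at most $K$ pieces and a Lipschitz constant depending only on $N$. Also $\gamma(x,0)=x_c$, and $\gamma(x,1)=x$ if $x\in c_2$. Define
$$W(x,\mu,\zeta)=\begin{cases}0&\mu=0,\\ \mu\,w_{x_c}(\zeta/\mu)&0<\mu\leq1,\\ w_{\gamma(x,\mu-1)}(\zeta)&1\leq\mu\leq2.\end{cases}$$
The middle line is the cone on a PL map, so $W$ is PL in all its variables. It vanishes unless $\zeta$ is in the interior of $B$, and by (F1) it has at most $K$ pieces on $c_1\times[0,2]\times(B\cap Z)$.

The map $W$ is $K$-Lipschitz in $\zeta$ and $K\rho^2$-Lipschitz in $(x,\mu)$. For $\mu\geq1$, the latter follows from \eqref{tangent eq}. For $0<\mu'<\mu\leq1$, the two values vanish unless $\zeta/\mu\in B$, and then their difference is at most $(\mu-\mu')(e+K|\zeta|/\mu)\leq K\eta(\mu-\mu')$. Moreover, each map $\zeta\mapsto\zeta+W^2(x,\mu,\zeta)$ is a $K$-bi-Lipschitz homeomorphism of $Z$. It is the identity, one of the maps from Step 4, or the conjugate of $\phi_{x_c}$ by a dilation.

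For $0\leq t\leq 1$ put
$$V_{x,t}(\zeta)=W\bigl(x,\ \min(2t,\ \delta(x)/\rho-1),\ \zeta\bigr)\qquad(x\in c_1).$$
This vanishes for $x$ in the frontier of $c_1$, and we extend it by zero to all $x\in\R^I$. It is $K\rho$-Lipschitz in $(x,t)$. Define
$$H_t(x,\zeta)=(x,\zeta)+V_{x,t}(\zeta)\qquad\text{on }\R^I\times Z.$$
If the subscript $x$ is held fixed, this is a $K$-bi-Lipschitz map, being a shear combined with a bi-Lipschitz homeomorphism of $Z$. Letting the subscript vary changes distances between images by at most $K\rho|x-x'|$. So $H_t$ is $K$-bi-Lipschitz. It is also onto. Given $(x',\zeta')$, let $\zeta(x)$ solve $\zeta+V^2_{x,t}(\zeta)=\zeta'$. The map $x\mapsto x'-V^1_{x,t}(\zeta(x))$ is continuous and bounded, so it has a fixed point $x$ by Brouwer's theorem, and $H_t(x,\zeta(x))=(x',\zeta')$.

Now $H_t$ is the identity unless $(x,\zeta)$ is in the interior of $c_1\times B$. It therefore restricts to a homeomorphism of $T$ that extends by the identity to $Y$. Doing this on all the tubes at once gives a PL isotopy $h_t$ with $h_0=\id$. There are at most $K$ tubes and they are disjoint, so the isotopy has complexity at most $K$ by (F1) and (F2).

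In the original coordinates, a nonzero vector $h_t(y)-y$ has the form $\lambda(f(y')-y')$, where $0<\lambda\leq1$ and $y'$ is a point of the same tube, in the same open face of the cube as $y$. This proves (i), and shows that $h_t$ is adapted to $f$.

Finally, $h_1=f$ on the part of each tube over $c_3$. Let $y=(x,z)\in\Omega$ satisfy $h_1(y)\neq f(y)$, and suppose that $y$ is not within $\eta$ of a steep plane. One of the two maps moves $y$, so $y$ lies in a tube or within $\eta$ of a flat plane. If $\delta(x)\geq3\rho$, then in either case $y$ lies in one of our tubes over $c_3$, which is impossible. So $x$ is within $3\rho$ of a wall, and $y$ is within $K\rho$ of the part of a flat plane over that wall. These parts are at most $K$ planes of dimension $|I|-1$, whose types come later than $I$. Together with the steep planes, they give (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{deform thm}]
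We may assume $\eta>0$. Put $k_0=2^Nk$, $\eta_0=\eta$, $f_0=f$, and $\Omega_j=\Omega((2^N-j)/k_0)$. For $j=1,\ldots,2^N$, apply Lemma \ref{step lem} to $f_{j-1}$ and $\Omega_j$, with parameters $k_{j-1}$ and $\eta_{j-1}$. At the first step we use the single plane $\R^N$. Call the resulting isotopy $h^j_t$, and set $f_j=(h^j_1)^{-1}f_{j-1}$.

The points moved by $f_j$ are those where $h^j_1\neq f_{j-1}$, and $h^j_1$ carries $\Omega_j$ into $\Omega_{j-1}$. So $f_j$ satisfies on $\Omega_j$ the hypotheses for the next step, with $k_j=k_{j-1}^{C'}$ and $\eta_j=k_j\eta_{j-1}^{1/3}$ for some $C'=C'(N)$. Every $k_j$ is at most a fixed power of $k$, and $\eta_j$ is at most such a power times $\eta^{3^{-j}}$. All the smallness requirements are therefore met if $C$ is large.

At the end there are no planes left, so $f_{2^N}$ is the identity on $\Omega$. By (i) and induction, $f_j$ moves points of $\Omega_j$ by at most $2^j\eta$, and $d(h^j_t,\id)\leq2^{j-1}\eta$. The isotopy $h_t=h^1_t\cdots h^{2^N}_t$ has the required properties.
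\end{proof}

\subsection{Filling small spheres}

We return to $G=\PL(X,A)$.

\begin{corollary}\label{fill cor}
For each $q\geq1$ there is a constant $C=C(X,A,q)$ with the following property. Let $F:\del\Delta^q\to G$ be a PL family of complexity at most $k\geq2$, whose image has $d$-diameter at most $\eta\leq k^{-C}$. Then $F$ extends to a PL family $\Delta^q\to G$ of complexity at most $k^C$, whose image has $d$-diameter at most $C\eta$.
\end{corollary}

\begin{proof}
Multiplying on the right by the inverse of one value, we may assume that $F$ takes the value $\id$. This preserves distances, and changes complexity polynomially. Identify $\del\Delta^q$ and $(X,A)$ with unions of faces of cubes, and apply Theorem \ref{deform thm} with $\Omega=Y=\del\Delta^q\times X$. The isotopy is adapted, so it fixes $\del\Delta^q\times A$ and commutes with projection to $\del\Delta^q$. It is thus a PL family over $\del\Delta^q\times[0,1]$ joining the identity to $F$. Use it on a fixed collar of $\del\Delta^q$, and use the identity on the rest of $\Delta^q$.
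\end{proof}

\begin{remark}\label{torus rk}
For $n\geq5$, the torus $T^n$ has a PL homeomorphism homotopic to the identity whose mapping torus is a fake torus, and the odd covers of a fake torus are again fake \cite{HS,KS}. For odd $m$, lift this homeomorphism through $x\mapsto mx$. A suitable lift has complexity $O(m^n)$ and distance $O(1/m)$ from the identity, yet is not PL isotopic to the identity. So Theorem \ref{isotopy thm} fails for $T^n$ with any threshold $k^{-a}$, $a<1/n$.
\end{remark}

\section{Completing the proof}

We now deform continuous families to PL families. The method is the classical extension over skeleta used for locally connected spaces. Polynomial bounds are what keep the deformation bounded, and hence continuous in $\overline G$.

\begin{proposition}\label{straighten prop}
Let $(P,Q)$ be a compact polyhedral pair, and let $F:P\to\overline G$ be continuous, with $F|_Q$ a PL family. For some integer $j_0$, there is a continuous map $\Phi:P\times[j_0,\infty]\to\overline G$ such that
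\begin{itemize}
\item $\Phi(p,t)=F(p)$ if $t=\infty$ or $p\in Q$, and
\item $\Phi$ is a PL family over $P\times[j_0,j]$ for each finite $j$.
\end{itemize}
If $F$ takes its values in one $G_k$, then $\Phi$ can be chosen with values in one $G_l$.
\end{proposition}

\begin{proof}
Since convergent sequences are bounded, the compact set $F(P)$ is bounded. So the decreasing sequence
$$\epsilon_j=2^{-j}+\sup_{p\in P}\alpha_j(F(p))$$
satisfies $j^r\epsilon_j\to0$ for all $r$. The pullbacks of $F|_Q$ by affine maps $\Delta^q\to Q$, for $q\leq\dim P+1$, have complexity bounded by some $k_0\geq2$, which we take also to bound the complexity of the identity. If $F(P)\subset G_k$, take $k_0\geq k$ and put $\kappa_j=k_0$ for all $j$. Otherwise put $\kappa_j=j+1$. The integer $j_0\geq k_0$ will be chosen below.

Triangulate $P\times[j_0,\infty)$ locally finitely, with $Q\times[j_0,\infty)$ and the sets $P\times\{j\}$ as subcomplexes. The \emph{level} of a simplex is the largest integer $j$ for which it lies in $P\times[j,j+1]$. Make the triangulation so fine that $F(p)$ varies by at most $\epsilon_j$, in the metric $d$, on each simplex of level $j$. Order the vertices, so that each simplex is identified with a standard one. Complexity over a simplex is measured using this identification.

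Set $\Phi(p,t)=F(p)$ for $p\in Q$. At any other vertex $(p,t)$, of level $j$, let $\Phi(p,t)$ be a point of $G_j$ nearest to $F(p)$. We extend over the skeleta so that, on every $q$-simplex of level $j$,
\begin{equation}\label{skeleton eq}
\Phi\text{ has complexity at most }\kappa_j^{C_q},\qquad d(\Phi(p,t),F(p))\leq C_q\epsilon_j.
\end{equation}
The constants $C_q$ will not depend on $j_0$ or on the triangulation.

These bounds hold at vertices and over $Q$. Suppose that they hold below dimension $q$, and consider a remaining $q$-simplex of level $j$. Its faces have level $j$ or $j+1$, and $\kappa_{j+1}\leq\kappa_j^2$. By (F2), the family on its boundary has complexity at most a fixed power of $\kappa_j$. Its image has diameter at most $(2C_{q-1}+1)\epsilon_j$. Since $\epsilon_j$ decays faster than every power of $\kappa_j$, Corollary \ref{fill cor} applies when $j_0$ is large, and gives \eqref{skeleton eq}. Only finitely many $q$ occur, so one $j_0$ serves for all.

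Put $\Phi(p,\infty)=F(p)$. By \eqref{skeleton eq}, $\Phi$ is continuous for the uniform topology. A value $g=\Phi(p,t)$ on a simplex of level $j$ lies in $G_{\kappa_j^C}$ and within $C\epsilon_j$ of $F(p)$, for a fixed integer $C$. Hence $\alpha_i(g)=0$ for $i\geq\kappa_j^C$, while $\alpha_i(g)\leq\alpha_i(F(p))+C\epsilon_j$ for all $i$. It follows that
$$\|g\|_r\leq\|F(p)\|_r+C\kappa_j^{Cr}\epsilon_j.$$
So $\Phi$ has bounded image, and is continuous by Proposition \ref{polish prop}. When $\kappa_j=k_0$, its image lies in $G_{k_0^C}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main thm}]
In view of Proposition \ref{polish prop}, only the weak equivalences remain. Let $H$ be any of $G_{\lim}$, $G$ and $\overline G$. By Proposition \ref{straighten prop}, a continuous map $P\to H$ that is a PL family on $Q$ is homotopic in $H$, relative to $Q$, to a PL family.

The simplicial group $\PL_\bullet(X,A)$ is a Kan complex. So its $\pi_q$ consists of the PL families over $\Delta^q$ that are the identity on $\del\Delta^q$, modulo PL homotopy relative to the boundary. Taking $(P,Q)=(\Delta^q,\del\Delta^q)$ shows that its map to $\pi_q(H)$ is onto. Taking $P=\Delta^q\times[0,1]$ and $Q=\del P$ shows that this map is injective. This holds for every $q\geq0$ and all three choices of $H$.
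\end{proof}

\subsection{Euclidean space}

We deduce Theorem \ref{euclid thm} from the case of a sphere with a marked point. Let $S=\del[0,1]^{n+1}$, and denote its vertex $0$ by $*$. Write $B_\lambda=[-\lambda,\lambda]^n$. Fix a PL identification of $S\setminus\{*\}$ with $\R^n$ under which $B_1$ and $B_2$ are the sets $\{|y|\geq\frac12\}$ and $\{|y|\geq\frac14\}$. Put $\Gamma=\PLbar(S,*)$.

Define $\Lambda=\PLbar(\R^n)$ to be the set of homeomorphisms of $\R^n$ that agree on each $B_\lambda$ with some element of $\Gamma$. A basic neighborhood of the identity is specified by $\lambda$ and an identity neighborhood $U\subset\Gamma$. It consists of the elements agreeing on $B_\lambda$ with an element of $U$. Products, inverses and conjugates can be computed on any cube using representatives in $\Gamma$ on a larger cube. Elements of $\Gamma$ near the identity, and their inverses, carry $B_\lambda$ into $B_{\lambda+1}$. It follows that $\Lambda$ is a topological group, with continuous inclusions $\Gamma\subset\Lambda\subset\Homeo(\R^n)$.

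Let $\Gamma_\lambda\subset\Gamma$ and $\Lambda_\lambda\subset\Lambda$ be the closed subgroups fixing $B_\lambda$ pointwise. The inverse limit of the coset spaces $\Gamma/\Gamma_j$ is a Polish space whose points are embeddings $\R^n\to\R^n$. By the definition of its topology, $\Lambda$ is the subspace of surjective embeddings. The condition that the image contain a given cube is open, by degree theory. So $\Lambda$ is a $G_\delta$ subset, and is Polish.

\begin{lemma}\label{local lem}
$\Lambda$ contains every PL homeomorphism of $\R^n$. If PL homeomorphisms $f_i$ converge locally uniformly to a PL homeomorphism $f$, with bounded complexity on each cube, then $f_i\to f$ in $\Lambda$.
\end{lemma}

\begin{proof}
The closed complement of a PL $n$-ball in $S$ is a PL ball \cite[Chapter 3]{RS}. By coning from $*$, every PL embedding $B_\lambda\to\R^n$ therefore extends to an element of $\PL(S,*)$. This proves the first statement.

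For the second, we may assume $f=\id$. Extend $f_i|_{B_{\lambda+2}}$ in this way. For large $i$ the extensions are $(k,\eta_i)$-small on $B_{\lambda+1}$, with $k$ fixed and $\eta_i\to0$. Theorem \ref{deform thm} gives elements of $\PL(S,*)$ that agree with $f_i$ on $B_\lambda$, have bounded complexity, and converge uniformly to the identity. They converge in $\Gamma$.
\end{proof}

In particular, PL families are continuous in $\Lambda$, and so is the inclusion of $\GL_n(\R)$.

\begin{lemma}\label{contract lem}
Each of $\Lambda_2$ and $\Gamma_2$ has a contraction fixing the identity. Hence both are contractible and locally contractible.
\end{lemma}

\begin{proof}
On $\Lambda_2$, send $f$ to $x\mapsto t^{-1}f(tx)$ for $0<t\leq1$, and to the identity for $t=0$. For $t>0$ this is conjugation by an element of $\GL_n(\R)$, so is continuous. Its value lies in $\Lambda_{2/t}$, which gives continuity at $t=0$.

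On $\Gamma_2$, use the Alexander trick at $*$. For a homeomorphism $f$ of $S$ fixing $B_1$ and $*$, let $f_t(y)=tf(y/t)$ when $|y|\leq t/2$, and $f_t(y)=y$ otherwise, with $f_0=\id$. This is jointly continuous in the uniform topology, and $f_t$ fixes $B_2$ if $f$ does. It remains to see that the $f_t$ form a bounded set when $f$ ranges over a bounded subset of $\Gamma_2$.

Let $g\in G_k\subset\PL(S,*)$ be nearest to $f$. It is $(k,k\alpha_k(f))$-small on $B_2$. For $k$ large, uniformly in $f$, Theorem \ref{deform thm} applies with $\Omega=B_1$. The map $g'=h_1^{-1}g$ then fixes $B_1$ and $*$, has complexity at most $k^C$, and is within $Ck\alpha_k(f)$ of $f$. After increasing $C$, every $g'_t$ has complexity at most $k^C$. Since $d(g'_t,f_t)\leq d(g',f)$, we get $\alpha_{k^C}(f_t)\leq Ck\alpha_k(f)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{euclid thm}]
We use the following case of Michael's selection theorem \cite[Theorem 1.2]{Michael}. Let $H_0$ be a closed, contractible, locally contractible subgroup of a Polish group $H$, and let $(P,Q)$ be a compact polyhedral pair. Then any lift to $H$ over $Q$ of a map $P\to H/H_0$ extends over $P$. (The quotient map is open, and by homogeneity the cosets are equi-locally connected in every dimension.) In particular, $H\to H/H_0$ is a weak equivalence.

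Restriction to $B_2$ is a continuous open surjection $\Lambda\to\Gamma/\Gamma_2$, so $\Lambda/\Lambda_2=\Gamma/\Gamma_2$. By Lemma \ref{contract lem}, both $\Gamma$ and $\Lambda$ map to this space by weak equivalences. Hence $\Gamma\to\Lambda$ is a weak equivalence. Consider the commutative square
$$\begin{array}{ccc}\PL_\bullet(S,*)&\longrightarrow&\Sing\Gamma\\ \downarrow&&\downarrow\\ \PL_\bullet(\R^n)&\longrightarrow&\Sing\Lambda.\end{array}$$
The top map is a weak equivalence by Theorem \ref{main thm}, and the left map is one by Kuiper and Lashof \cite{KL}. So the bottom map is one too.

Finally, let $\xi\subset P\times\R^N$ be a vector bundle, smooth over each simplex of the compact polyhedron $P$, and let $\pi_p$ be the orthogonal projection onto its fiber over $p$. The usual triangulation of $\xi$ is a PL $\R^n$-bundle $\xi'$ with a fiber preserving, nondegenerate piecewise differentiable homeomorphism $\varphi:\xi'\to\xi$ \cite{LR}. In the fine $C^1$ topology, piecewise differentiable maps can be approximated by PL maps, and close approximations to nondegenerate embeddings are again such embeddings \cite[\S\S8--9]{Munkres}. Approximate the $\R^N$-component of $\varphi$ by a PL map $\psi$, and put $\varphi'(v)=(p,\pi_p\psi(v))$ for $v$ over $p$.

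If the approximation is close enough, $\varphi'$ is a nondegenerate embedding that is proper on each fiber, hence a homeomorphism $\xi'\to\xi$. In local trivializations it is given by PL homeomorphisms of $\R^n$, whose complexity on each cube is locally bounded in $p$. By Lemma \ref{local lem}, they depend continuously on $p$ as elements of $\Lambda$. Thus $\xi'$ and $\xi$ are isomorphic as bundles with structure group $\Lambda$.
\end{proof}

\end{document}
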